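\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thA}{Classification Theorem}
\newtheorem*{thB}{Decidability Theorem}
\newtheorem*{thC}{Commensurability Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

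\begin{document}
\title[3-manifold groups with arithmetic pieces]
{Quasi-isometric classification of 3-manifold groups with arithmetic hyperbolic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to quasi-isometry the fundamental groups of irreducible non-geometric 3-manifolds whose geometric pieces are all hyperbolic, with no restriction on arithmeticity. The classification is algorithmic. We also determine exactly which of these quasi-isometry classes consist of a single commensurability class.
\end{abstract}
\maketitle

\section{Introduction}

Behrstock and Neumann classified graph manifold groups up to quasi-isometry in \cite{BN1}. In \cite{BN2} they allowed hyperbolic pieces, provided that each component of the union of these pieces contains a non-arithmetic one. They identified the manifolds built entirely from arithmetic hyperbolic pieces as the essential case left open. This paper settles that case.

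Throughout, a \emph{manifold} is a compact connected orientable irreducible non-geometric $3$--manifold, with empty or toral boundary, whose geometric pieces are all hyperbolic. We make no claim about manifolds that also have Seifert fibered pieces.

By theorems of Kapovich--Leeb and Schwartz, a quasi-isometry of the universal cover acts on each piece $v$ by an isometry of $\H^3$. The orientation preserving isometries that arise from quasi-isometries preserving $v$ form the \emph{local group} $L_v$. One non-arithmetic piece forces all local groups to be discrete, and the classification of \cite{BN2} rests on this. If all pieces are arithmetic, the local groups can be dense in $\PGL_2(\C)$. Quasi-isometries then rescale the horospheres, and one has to decide whether the scale factors can be kept bounded along the whole tree of pieces.

Our classifying object is again a finite labelled graph, the \emph{minimal graph} (Definition \ref{def:graph}). Its vertices are labelled by local groups, and its edges by gluing maps and by finitely many numbers called \emph{shifts}. The shifts are measured in Bruhat--Tits trees. They occur only when the local groups are not discrete, and they cannot be omitted (Remark \ref{rem:example}).

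\begin{thA}
Every manifold has a minimal graph. Two manifolds have quasi-isometric fundamental groups if and only if their minimal graphs are isomorphic, up to mirror image.
\end{thA}

\begin{thB}
There is an algorithm which, given two triangulated manifolds, decides whether their fundamental groups are quasi-isometric.
\end{thB}

Call a manifold \emph{rigid} if its local groups are discrete, and \emph{flexible} otherwise. Proposition \ref{prop:criterion} characterizes flexibility in terms of congruence subgroups.

\begin{thC}
If $M$ is rigid, every manifold whose group is quasi-isometric to $\pi_1(M)$ is commensurable with $M$. If $M$ is flexible, such manifolds fall into infinitely many commensurability classes. There is an algorithm which decides which case holds.
\end{thC}

The main step is Theorem \ref{th:band}. It says that in a flexible manifold the scaling at each prime is governed by a single invariant number for each torus. No congruence hypothesis on the pieces is needed.

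Since \cite{BN2}, Ha\"issinsky and Lecuire have shown that the class of $3$--manifold groups is quasi-isometrically rigid \cite{HLe}, and Ha\"issinsky and Luo have classified Kleinian groups up to quasi-isometry \cite{HLu}; see also the survey \cite{Fr}. These results do not classify the groups considered here. The shifts play a role like that of the stretch factors of Cashen and Martin for two-ended splittings \cite{CM}. Commensurability was proved in \cite{BN2} for manifolds with a non-arithmetic piece whose graph is a tree with manifold labels, assuming a conjecture on covers of cusps. The rigid half of our third theorem is a short counting argument in the tradition of Leighton's theorem \cite{Le,Wo,SGW}. The substance of that theorem is that it locates the dividing line exactly.

\section{Correspondences}\label{sec:corr}

The class in $H^1(M;\Z/2)$ dual to the union of the cutting surfaces determines a connected cover of degree at most two. In this cover the cutting surfaces are tori, and the pieces fall into two \emph{sides}, with each torus joining opposite sides. We replace $M$ by this cover. We orient the pieces on one side as in $M$ and the others oppositely, so that the gluing maps preserve boundary orientations. Reversing all these orientations gives the \emph{mirror image}.

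Write the piece $v$ as $\H^3/\Gamma_v$ with $\Gamma_v\subset\PGL_2(\C)$. A \emph{cusp point} is a parabolic fixed point $\xi$ of $\Gamma_v$, and a \emph{cusp} is an orbit of cusp points. The stabilizer $\Gamma_\xi$ spans a two-dimensional $\Q$--vector space $W_\xi$ in the complex line of translations fixing $\xi$. A \emph{frame} at $\xi$ is a positively oriented basis of $W_\xi$.

The gluing maps define an involution $\sigma$ on the set of frames modulo the groups $\Gamma_v$. We let $\sigma$ be the identity at the cusps coming from $\partial M$. It commutes with change of basis, and so acts on cusps too. We do not distinguish in notation between a frame and its orbit.

\begin{definition}
Let $v,v'$ be pieces of $M,M'$. An \emph{arrow} from $v$ to $v'$ is an element $g\in\PGL_2(\C)$ such that $g\Gamma_vg^{-1}$ is commensurable with $\Gamma_{v'}$, and $g$ maps the cusp points coming from $\partial M$ onto those coming from $\partial M'$. The pieces $v,v'$ are part of the data. A set $R$ of arrows defines a relation
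$$R_*=\{(\beta,g\beta): g\in R\}$$
on orbits of frames. We call $R$ \emph{closed} if it is a union of double cosets $\Gamma_{v'}g\Gamma_v$ and $R_*$ is invariant under $\sigma\times\sigma$. A \emph{correspondence} is a nonempty closed set consisting of finitely many double cosets.
\end{definition}

By connectedness, a correspondence has arrows out of every piece of $M$ and into every piece of $M'$. Inverses, composites and finite unions of correspondences are correspondences.

\begin{proposition}\label{prop:qi}
The groups $\pi_1(M)$ and $\pi_1(M')$ are quasi-isometric if and only if there is a correspondence from $M$ to $M'$ or to its mirror image.
\end{proposition}
\begin{proof}
We use two theorems, as in \cite[Section 4]{BN2}. By Kapovich and Leeb \cite{KL}, a quasi-isometry $\widetilde M\to\widetilde M'$ induces an isomorphism of the trees of pieces, and takes each piece uniformly close to the corresponding piece. By Schwartz \cite{Sch}, on each neutered piece it is uniformly close to an isometry of $\H^3$ commensurating the two lattices.

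On a flat between two pieces the two isometries induce affine maps a bounded distance apart, so their linear parts agree. In particular, after passing to the mirror image if necessary, all the isometries preserve orientation, and their double cosets form a closed set. To see that there are finitely many double cosets, compose with elements of $\Gamma_{v'}$ to put the isometries in a compact set. Each takes every removed horoball uniformly close to a member of a locally finite family of horoballs. So a convergent sequence of them is eventually constant on each cusp point, and hence eventually constant.

Conversely, let $R$ be a correspondence. Each arrow of $R$, followed by a bounded adjustment of horoball sizes, gives a quasi-isometry of neutered pieces that is affine on flats, with uniform constants. Use one such map on a first piece of $\widetilde M$. Since $R$ is closed, on each adjacent piece there is an arrow with the same linear part on the common flat. After composing it with a covering translation of the image flat, the two maps differ there by a uniformly bounded amount. Continuing over the tree gives a map $\widetilde M\to\widetilde M'$ which is coarsely Lipschitz and has a coarsely Lipschitz inverse.
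\end{proof}

Let $L$ be the union of all correspondences from $M$ to itself. It is a closed set of arrows, and a groupoid. The \emph{local group} $L_v$ consists of its arrows from $v$ to $v$. The orbits of $L$ on pieces, cusps or frames are called \emph{$L$--classes}.

\section{Local groups}\label{sec:local}

If $\Gamma_v$ is non-arithmetic then $L_v$ is discrete, by Margulis's commensurator theorem \cite{Ma}. If $\Gamma_v$ is arithmetic, we choose coordinates in which it is commensurable with $\PSL_2(\OO)$, where $\OO$ is the ring of integers of an imaginary quadratic field $k=k_v$. Then $L_v\subset\PGL_2(k)$, and the set of cusp points is $\PP^1(k)$; see \cite{MR}.

For a prime $\p$ of $k$ over $p$, let $X_\p$ be the Bruhat--Tits tree of $\PGL_2(k_\p)$, with edges of length $\log_p|\OO/\p|$. Its space of ends is $E_\p=\PP^1(k_\p)$. Each arithmetic piece has its own copies of these spaces.

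Let $\A$ be the ring of finite adeles of $k$, and put
$$\G=\{g\in\GL_2(\A):\det g\in k^*\}/k^*,$$
with the image of $\SL_2(\A)$ as an open subgroup. By strong approximation $\PGL_2(k)$ is dense in $\G$. Let $\Gamma(n)\subset\SL_2(\OO)$ and $K(n)=\prod K_\p\subset\SL_2(\widehat\OO)$ be the principal congruence subgroups of level $n$. We use the same names for their images in $\G$.

The closure $\widehat\Gamma_v$ of $\Gamma_v$ in $\G$ is compact and open. Put $\overline\Gamma_v=\widehat\Gamma_v\cap\PGL_2(k)$. We fix an integer $n$, divisible by the discriminants of all the fields, such that for each arithmetic piece:
\begin{itemize}
\item $K(n)\subset\widehat\Gamma_v$;
\item for $\p\nmid n$, each $\Gamma_\xi$ is dense in the group of unipotent elements of $\SL_2(\OO_\p)$ fixing $\xi$.
\end{itemize}
Both conditions hold if $n$ is divisible by the square of the index of a normal subgroup of $\PSL_2(\OO)$ contained in $\Gamma_v$. We also fix a base point $o\in X_\p$ fixed by $\Gamma_v$. For $\p\nmid n$ the only such point is the standard vertex.

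Let $S_v$ be the set of primes $\p$ for which $L_v$ has unbounded orbits in $X_\p$. The next lemma is of a familiar kind (compare \cite{Ve}).

\begin{lemma}\label{le:local}
If $S_v=\emptyset$ then $L_v$ is a lattice. Otherwise $L_v$ is the intersection of $\PGL_2(k)$ with an open subgroup $\widehat L_v\subset\G$ containing $\widehat\Gamma_v$ and all $\SL_2(k_\p)$ with $\p\in S_v$.
\end{lemma}
\begin{proof}
For $\p\notin S_v$ the group $L_v$ fixes a point of $X_\p$, which is the standard vertex if $\p\nmid n$. This gives the first statement.

Let $\widehat L_v$ be the closure of $L_v$, and let $\p\in S_v$. The open subgroup $\widehat L_v\cap\SL_2(k_\p)$ of $\SL_2(k_\p)$ is normalized by $L_v$. If it were compact, its fixed set in $X_\p$ would be nonempty, bounded and $L_v$--invariant. Proper open subgroups of $\SL_2(k_\p)$ are compact \cite{Pr}, so $\SL_2(k_\p)\subset\widehat L_v$.

Now $L_v$ has finite index in $\widehat L_v\cap\PGL_2(k)=L_v\Gamma(n)$. It therefore contains the image of a finite index subgroup of $\SL_2(\OO[1/\p])$. Serre proved that every such subgroup contains a principal congruence subgroup \cite{Se}. So $L_v$ is open, and hence closed, in the topology induced from $\G$.
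\end{proof}

Suppose all pieces are arithmetic. If all gluing maps are complex linear, the fields $k_v$ coincide, and we call every prime of this field \emph{admissible}. Otherwise the \emph{admissible} primes are the rational primes that split in no $k_v$, each identified with the prime above it in every $k_v$.

\begin{lemma}
If $M$ is flexible, all its pieces are arithmetic, and the sets $S_v$ are all equal to one nonempty set $S$ of admissible primes.
\end{lemma}
\begin{proof}
Let $\p\in S_v$, and let $w$ be glued to $v$ at the cusp point $\xi$. By Lemma \ref{le:local}, some element of $L_v$ fixes $\xi$ and multiplies $W_\xi$ by a generator $\alpha$ of a positive power of $\p$. Since $L$ is closed, the gluing map conjugates this multiplication to the linear part of an element of $L_w$ fixing a cusp point. As $|\alpha|\ne1$, the group $L_w$ is not discrete, so $w$ is arithmetic.

If $\p$ is split then $\alpha$ is not real. The gluing map preserves orientation, so it must then be complex linear, and $\p\in S_w$. By connectedness all gluing maps are complex linear, and the same argument now gives $S_v=S_w$. If no $S_v$ contains a split prime, we can always take $\alpha$ to be a power of $p$, and all primes of $k_w$ over $p$ lie in $S_w$.
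\end{proof}

For rigid $M$ we put $S=\emptyset$.

Let $\p$ be admissible and $\beta$ a frame at $\xi$. The group $W_\xi\otimes_kk_\p$ acts on $X_\p$, transitively on each horosphere about $\xi$. Give it the Haar measure for which the closure of the lattice spanned by $\beta$ has mass one. For a vertex $x$, let $b_\beta(x)$ be $-\log_p$ of the measure of the stabilizer of $x$. Extended linearly over edges, $b_\beta$ is a Busemann function decreasing towards $\xi$, and $b_{g\beta}(gx)=b_\beta(x)$.

By admissibility the gluing maps extend to the groups $W_\xi\otimes_kk_\p$. So a change of basis adds the same constant to $b_\beta$ and to $b_{\sigma\beta}$. The \emph{height}
$$h(\beta)=b_{\sigma\beta}(o)-b_\beta(o)$$
therefore depends only on the cusp. It satisfies $h\circ\sigma=-h$, and it vanishes if $\p\nmid n$. The \emph{lag} at $\p$ of a pair of frames is $\lambda(\beta,\beta')=b_{\beta'}(o)-b_\beta(o)$. Thus
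\begin{equation}\label{eq:lag}
\lambda(\sigma\beta,\sigma\beta')=\lambda(\beta,\beta')+h(\beta')-h(\beta).
\end{equation}
The lag of $(\beta,g\beta)$ is $\lambda(g,\xi):=b_\xi(g^{-1}o)-b_\xi(o)$, where $b_\xi$ is any Busemann function at $\xi$. This expression makes sense for all $\xi\in E_\p$, and is locally constant in $\xi$.

\section{Weighted systems}\label{sec:systems}

In this section and the next, $M$ is flexible. We will study one prime at a time. The difficulty is that a cusp is not determined by its position at that prime, or even by its position at all primes. Proposition \ref{prop:system} shows that the missing information does not matter.

Let $P\subset S$ be finite and nonempty, and put $E_P=\prod_{\p\in P}E_\p$. A \emph{$P$--direction} is an orbit of some $\widehat\Gamma_v$ on its copy of $E_P$. Directions are open and finite in number. Each cusp is dense in one direction, and each direction contains a cusp.

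A \emph{move} is a pair $(g,U)$, where $g\in L$ and $U\subset E_P$ is a nonempty compact open set such that $U$ and $gU$ each lie in a single direction. A finite set of moves is the edge set of a directed graph on directions. It also defines directed graphs on cusps and on orbits of frames, whose edges we call \emph{steps}: these are $\xi\to g\xi$ and $\beta\to g\beta$, for $\beta$ a frame at $\xi\in U$.

By density, \emph{a path of directions lifts to a path of cusps or frames with any prescribed lift of its start, or of its end.} Paths of frames of bounded length are themselves the steps of a finite set of moves. Indeed, in a composite $g_2\gamma g_1$ with $\gamma\in\Gamma_v$, only the coset of $\gamma$ modulo a finite index subgroup matters. By subdividing the sets $U$, we may regard moves for $P$ as moves for any larger set of primes.

Suppose a finite set of moves makes a set $J$ of directions strongly connected. A \emph{word} at $\zeta\in E_P$ is a product $\kappa_mg_m\cdots\kappa_1g_1\kappa_0$, where the $(g_i,U_i)$ are among the moves, the $\kappa_i$ lie in the groups $\widehat\Gamma_v$, and $\kappa_{i-1}g_{i-1}\cdots\kappa_0\zeta\in U_i$ for each $i$. For $\zeta$ in a direction of $J$, the words at $\zeta$ that fix $\zeta$ form a semigroup $\Sigma_\zeta\subset\widehat L_v$.

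Let $Q(J)$ be the set of primes outside $P$ at which $\Sigma_\zeta$ is unbounded. It does not depend on $\zeta$, since there are words leading from any choice to any other. It is a finite subset of $S$, since at each of its primes some move fails to preserve base points.

\begin{lemma}\label{le:rec}
If $Q(J)=\emptyset$, every step lies on a cycle of cusps.
\end{lemma}
\begin{proof}
Call an orbit of $\overline\Gamma_v$ on cusp points a \emph{coarse cusp}. We first show that a step $\xi\to g\xi$ lies on a cycle of coarse cusps. Complete $g$ to a word $s\in\Sigma_\xi$, and represent $s^2$ by $s_0\in\SL_2(\A)$. Away from $P$ the powers of $s_0$ lie in a compact group. At $P$, a vector $x\in k^2$ spanning $\xi$ is an eigenvector of $s_0$. Some power of its eigenvalue differs by local units from an element $\tau\in k^*$ that is a unit outside $P$. By compactness,
$$s_0^ix\in\tau^jK(n)x\qquad\text{for some }i,j\ge1.$$
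So $s^{2i}\in\widehat\Gamma_v\widehat B$, where $\widehat B$ is the closure in $\G$ of the stabilizer of $\xi$ in $\PGL_2(k)$. The set of coarse cusps of $v$ is $\widehat\Gamma_v\backslash\G/\widehat B$. Approximating the factors $\kappa$ of $s^{2i}$ by elements of the lattices gives the required coarse cycle.

For a coarse cusp $\overline\Gamma_v\eta$, consider the distribution of the cusp $\Gamma_v\gamma\eta$ when $\gamma$ is uniform in $\Gamma_v\backslash\overline\Gamma_v$. Given a step $\eta\to g'\eta$ of a move $(g',U')$, choose a congruence subgroup $\Delta\subset\overline\Gamma_v\cap g'^{-1}\overline\Gamma_{v'}g'$ with $\Delta\eta\subset U'$. Then $\overline\Gamma_v=\Gamma_v\Delta$ and $\overline\Gamma_{v'}=\Gamma_{v'}g'\Delta g'^{-1}$. So for $\gamma$ uniform in a suitable finite quotient of $\Delta$, the random step $\gamma\eta\to g'\gamma\eta$ has the two distributions as marginals. It equals the given step with positive probability.

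Let $H$ be the set of cusps reachable from $g\xi$. It follows that the probability of $H$ does not decrease along any step of coarse cusps, and that it increases along a step entering $H$. Around our coarse cycle it must be constant. So $H$ contains the cusp of $\xi$.
\end{proof}

A cycle of cusps lifts to a path between two frames at the same cusp. We call the lag of this pair the lag of the cycle.

\begin{lemma}\label{le:att}
Suppose $Q=Q(J)\neq\emptyset$. Let $A_J$ be the set of $(P\cup Q)$--directions over $J$ that can be reached from all $(P\cup Q)$--directions over $J$. Then $A_J$ is nonempty. A cusp over $J$ lies in $A_J$ if and only if it lies on a cycle whose lag is positive at every prime of $Q$.
\end{lemma}
\begin{proof}
Each orbit of $K_\q$ on $E_\q$ contains two ends whose rays from $o$ separate within a bounded distance. So there is a constant $C$ such that, for all $\q\in Q$, $s\in\Sigma_\zeta$ and $\eta\in E_\q$, some $\kappa\in K_\q$ satisfies
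$$\lambda(s,\kappa\eta)\ge\dist(o,so)-C .$$
Note that $K_Q:=\prod_{\q\in Q}K_\q$ lies in $\Sigma_\zeta$. For each $\q\in Q$ choose an element of $\Sigma_\zeta$ moving $o\in X_\q$ by more than $|Q|C$. Start from any point of $E_Q$ and apply these elements in turn, each preceded by a suitable element of $K_Q$. The total lag is positive at every prime of $Q$. Repeating this until a $K_Q$--orbit recurs, we obtain $a\in\Sigma_\zeta$ fixing a point $\eta\in E_Q$, with positive lag there at every prime of $Q$.

Any such $a$ is hyperbolic on each $X_\q$, with attracting end $\eta_\q$. Every point of $E_Q$ can be moved off the repelling ends by $K_Q$, and then converges to $\eta$ under powers of $a$. Hence the direction of $(\zeta,\eta)$ is in $A_J$. This shows that $A_J\ne\emptyset$. Taking $(\zeta,\eta)$ to be a cusp point, it also proves ``if.''

The set $A_J$ is strongly connected, and no move leaves it. From a cusp in $A_J$, follow a path to the direction of $(\zeta,\eta)$, and then lift the word $a^m$. For large $m$ this gives a path with arbitrarily large lags at $Q$. Lemma \ref{le:rec} applies to $A_J$, so the path can be closed up by one of bounded length.
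\end{proof}

\begin{definition}
A \emph{$P$--system} consists of a set of $P$--directions whose set of cusps is $\sigma$--invariant, a real function $h$ on these cusps with $h\circ\sigma=-h$, and finitely many moves between these directions, each with a real \emph{weight}. We require:
\begin{enumerate}
\item if $\beta\to\beta'$ is a step of weight $w$, there is a step $\sigma\beta\to\sigma\beta'$ of weight $w+h(\beta')-h(\beta)$;
\item every step lies on a cycle of cusps.
\end{enumerate}
\end{definition}

A \emph{potential} is a real function $f$ on the directions of a system. Applying it means adding $f(\text{end})-f(\text{start})$ to each weight, and replacing $h$ by $h_f=h+f\circ\sigma-f$. The result is again a system.

A weighted directed graph is \emph{max-balanced} if every edge lies on a cycle on which it has the least weight. Equivalently, for each set of vertices the largest weights entering and leaving it agree. Schneider and Schneider \cite{SS} showed that a finite strongly connected weighted graph can be max-balanced by a potential, unique up to an additive constant. If no cycle has positive total weight, then after max-balancing all weights are at most $0$, and the edges of weight $0$ are exactly those on cycles of weight $0$.

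\begin{proposition}\label{prop:system}
If the graph of directions of a $P$--system is max-balanced, then $h$ takes the same value at the two ends of every step.
\end{proposition}
\begin{proof}
We use induction on the number of primes in $S\setminus P$ at which some move fails to preserve base points.

Suppose $h$ changes along some step, and let $\Lambda$ be the largest weight of such a step. Replace each weight $w$ by $\min(w-\Lambda,0)$. Condition (1) persists, because if $h$ changes along a step then it also changes along the image of that step under $\sigma$. Call the moves and steps of new weight $0$ \emph{tight}. Every tight move lies on a tight cycle of directions. By (1), $h$ does not increase along a tight step, and it is unchanged exactly when the image step in (1) is tight. We will show that all these images are tight, contradicting the choice of $\Lambda$.

Since $h$ is constant on a tight cycle of cusps, the image of such a cycle is a tight cycle. By \eqref{eq:lag} it has the same lags.

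Call the strongly connected components of the tight graph of directions \emph{blocks}. For a block $J$, define $Q(J)$ and $A_J$ using its tight moves. Let $\mathcal J$ be a set of blocks whose set of cusps is $\sigma$--invariant; initially it is the set of all blocks. Choose $Q$ maximal among the $Q(J)$ with $J\in\mathcal J$, and let $\mathcal J_Q$ consist of the $J\in\mathcal J$ with $Q(J)=Q$. We claim that \emph{tight steps over $\mathcal J_Q$ have tight images, and the set of cusps over $\mathcal J_Q$ is $\sigma$--invariant.} Given this, we remove $\mathcal J_Q$ from $\mathcal J$ and repeat until no blocks remain.

If $Q=\emptyset$ then $\mathcal J_Q=\mathcal J$, and the claim follows from Lemma \ref{le:rec}. This covers the start of the induction.

Otherwise, let $\mathcal A$ be the set of cusps over $\mathcal J$ that lie on a tight cycle with positive lag at every prime of $Q$. Define $\mathcal B$ in the same way with negative lags. Both sets are $\sigma$--invariant, and both lie over $\mathcal J_Q$ by maximality of $Q$. By Lemma \ref{le:att}, $\mathcal A$ is the set of all cusps in the $A_J$ with $J\in\mathcal J_Q$. By that lemma and its analogue for the inverse moves, every cusp over $\mathcal J_Q$ lies on a tight path from $\mathcal B$ to $\mathcal A$.

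Form a $(P\cup Q)$--system on the union of these $A_J$. Its steps are all paths, tight or not, that start and end in $\mathcal A$ and have length at most the number of cusps. Their weights are the sums of the new weights. Let $f$ max-balance this system. No cycle has positive weight, so $f$ has a constant value $f(J)$ on each $A_J$.

For blocks $J,J'$ let $D(J,J')\in[-\infty,0]$ be the largest weight of a path from $J$ to $J'$. If both are in $\mathcal J_Q$, such a path can be lifted and extended by tight paths so as to run from $A_J$ to $A_{J'}$. A cycle meeting two blocks has negative weight. Hence
\begin{equation}\label{eq:strict}
D(J,J')+f(J')-f(J)<0\qquad(J\ne J').
\end{equation}
Extend $f$ to all blocks, one at a time, preserving \eqref{eq:strict}. A value at a new block $J''$ exists provided that
$$D(J,J'')+D(J'',J')+f(J')-f(J)<0$$
for all blocks $J,J'$ already treated. This holds by \eqref{eq:strict} if $J\ne J'$, and by negativity of cycles if $J=J'$. Apply $f$ to our $P$--system. The weights remain at most $0$, and the tight moves are unchanged.

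Let $Z$ be a component of the graph of cusps that meets $\mathcal A$. By induction $h_f$ has a constant value $\delta(Z)$ on $\mathcal A\cap Z$, and $\delta(\sigma Z)=-\delta(Z)$. Since $h_f$ does not increase along tight paths, every $e\in\mathcal B\cap Z$ satisfies
$$h_f(e)\ge\delta(Z)\qquad\text{and}\qquad -h_f(e)=h_f(\sigma e)\ge-\delta(Z).$$
So $h_f=\delta(Z)$ on $\mathcal B\cap Z$, and hence on all cusps of $Z$ over $\mathcal J_Q$. Thus tight steps over $\mathcal J_Q$ have tight images. In particular $\sigma$ takes tight paths ending in $\mathcal A$ to tight paths ending in $\mathcal A$. This proves the claim.
\end{proof}

\section{Bands}\label{sec:bands}

\begin{definition}
A \emph{band} at an admissible prime $\p$ assigns to each piece $v$ a nonempty compact connected $\Gamma_v$--invariant set $Y_v\subset X_\p$, such that
$$b_{\sigma\beta}(Y_w)=b_\beta(Y_v)+\delta(\beta)$$
whenever $\beta$ is a frame of $v$ and $\sigma\beta$ is a frame of $w$. Here $\delta$ is a real function of the cusp, the \emph{shift} of the band. The band is \emph{invariant} if $\delta$ is constant on each $L$--class of cusps.
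\end{definition}

For $\p\nmid n$ the base points form an invariant band with shift $0$.

\begin{theorem}\label{th:band}
A flexible manifold has an invariant band at every $\p\in S$.
\end{theorem}

The proof uses critical cycles and eigenvectors as in max-plus algebra \cite{BCOQ}. Step 3 is related to the equality of minimal and asymptotic joint displacement on trees \cite{BF}.

\begin{proof}
Choose a self-correspondence $R=R^{-1}$ that contains the identity arrows, relates any two cusps in the same $L$--class, and contains an element fixing a cusp point with positive lag at $\p$. Represent $R_*$ by finitely many moves for $P=\{\p\}$, each of constant lag. Let $\ell>0$ be the largest mean lag of a cycle of directions, and give each move the weight $\lambda-\ell$. By \eqref{eq:lag} this is a system, with $h$ the height.

No cycle has positive weight. Call a direction \emph{critical} if it lies on a cycle of weight $0$, and call the cusps and frames in it critical too. Let $D(\omega,\omega')$ be the largest weight of a path, possibly empty, from $\omega$ to $\omega'$.

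\smallskip\emph{Step 1: the critical cusps.}
After max-balancing, the critical cusps are those at which a step of weight $0$ starts, and by Proposition \ref{prop:system} the involution $\sigma$ preserves weights. So the set of critical cusps is $\sigma$--invariant.

By Lemma \ref{le:local} every orbit of $L_v$ is dense in $E_\p$. So if the $L$--class of one cusp of a piece contains a critical cusp, the same holds for all cusps of that piece. By connectedness, every $L$--class of cusps contains a critical cusp.

\smallskip\emph{Step 2: two functions compatible with the gluing.}
Return to the weights $\lambda-\ell$. By Step 1, the paths between critical cusps, of length at most the number of cusps, form a system on the critical directions. Let $f$ max-balance it; equivalently, $f$ max-balances the weights $D$. By Proposition \ref{prop:system} there is an $L$--invariant function $\delta$ on cusps that equals $h_f$ on critical cusps. Define
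\begin{align*}
F^+(\beta)&=\max\{b_{\beta'}(o)+f(\beta')-j\ell\},\\
F^-(\beta)&=\min\{b_{\beta'}(o)+f(\beta')+j\ell\},
\end{align*}
both taken over $j\ge0$ and critical $\beta'$ with $(\beta,\beta')\in R^j_*$. Since $R^j$ is closed,
\begin{equation}\label{eq:matched}
F^\pm(\sigma\beta)=F^\pm(\beta)+\delta(\beta).
\end{equation}
By path lifting, $F^\pm(\beta)-b_\beta(o)$ depends only on the direction of $\beta$. On critical directions it equals $f$, since max-balancing makes all weights at most $0$. An optimal path can be prolonged along a critical cycle without changing its value. Hence, for all $m\ge0$,
\begin{equation}\label{eq:eigen}
\max_{g\in R^m}F^+(g\beta)=F^+(\beta)+m\ell .
\end{equation}

\smallskip\emph{Step 3: centers.}
Write $F^+(\beta)=b_\beta(o)+\phi(\xi)$ for $\beta$ at $\xi$. Choose $\rho$ such that $\phi$ agrees on any two ends whose rays from $o$ share a segment of length $\rho$. For $g\in R^m$, let $\phi_g$ be the value of $\phi$ at some end whose ray from $o$ passes through $go$.

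If $\lambda(g,\xi)\ge2\rho$ then $F^+(g\beta)=b_\beta(g^{-1}o)+\phi_g$. If $\lambda(g,\xi)<2\rho$ and $m$ is large, both of these numbers are less than $F^+(\beta)+m\ell$. So \eqref{eq:eigen} gives
$$F^+(\beta)+m\ell=\max_{g\in R^m}\bigl(b_\beta(g^{-1}o)+\phi_g\bigr).$$
Up to a constant, the right side is the maximum of $b_\beta$ on a finite union of balls. In a tree, the maximum of a Busemann function on a compact set is its value at the circumcenter plus the circumradius. Hence there are points $c_v\in X_\p$ and numbers $r_v$ with
$$F^+(\beta)=b_\beta(c_v)+r_v$$
for all frames of $v$. This formula determines $c_v$, so $\Gamma_v$ fixes it.

For $g\in R$ from $v$ to $v'$, equation \eqref{eq:eigen} gives $\dist(gc_v,c_{v'})+r_{v'}-r_v\le\ell$. Since $R=R^{-1}$, we conclude that
\begin{equation}\label{eq:disp}
\dist(gc_v,c_{v'})\le\ell .
\end{equation}
From now on we use the $c_v$ as base points. This changes the weights by a potential. The max-balancing potential $f$ on the critical directions becomes $r$.

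\smallskip\emph{Step 4: $r$ is constant on the critical directions over each $L$--class of pieces.}
Let $\zeta$ be an end in a critical direction $\omega$. A critical cycle, of length $m$ say, gives a word $a$ fixing $\zeta$ with lag $m\ell$. By \eqref{eq:disp}, $a$ is hyperbolic with axis through the base point. Its repelling end $\zeta^*$ lies in a direction $\omega^*$ of the same piece, which is critical because of $a^{-1}$. Call $\omega^*$ \emph{opposite} to $\omega$. This is a symmetric relation. We claim that
\begin{equation}\label{eq:flip}
D(\omega_1,\omega_2)=D(\omega_2^*,\omega_1^*)
\end{equation}
for any choices of opposite directions.

Let $g$ be a word of weight $D(\omega_1,\omega_2)$ taking $\zeta_1\in\omega_1$ to $\zeta_2\in\omega_2$. Let $a_i,m_i,\zeta_i^*$ be as above, and let $c_1,c_2$ be the base points. Put $\eta=g^{-1}\zeta_2^*$, so that $\eta\neq\zeta_1$. For large $j$ the word $a_1^{-j}g^{-1}$ takes $\zeta_2^*$ into $\omega_1^*$, and both $a_1^jc_1$ and $g^{-1}c_2$ lie on the line from $\eta$ to $\zeta_1$. The lag of this word at $\zeta_2^*$ is therefore
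$$b_\eta(a_1^jc_1)-b_\eta(g^{-1}c_2)=b_{\zeta_1}(g^{-1}c_2)-b_{\zeta_1}(a_1^jc_1)=\lambda(g,\zeta_1)+jm_1\ell .$$
So it has the same weight as $g$. This gives one inequality in \eqref{eq:flip}, and symmetry gives the other.

By \eqref{eq:flip}, the weight of $\omega_1\to\omega_2$ after applying $-r$ equals the weight of $\omega_2^*\to\omega_1^*$ after applying $r$. So $-r$ is also a max-balancing potential. By uniqueness, $r$ is constant on each component, as asserted.

Subtract these constants from $f$. This changes $F^\pm$ and $\delta$ by $L$--invariant constants, and now $F^\pm(\beta)=b_\beta(c_v)$ for critical $\beta$.

\smallskip\emph{Step 5: the band.}
Let $Y_v^0$ be the finite $\Gamma_v$--invariant set of points $g^{-1}c_{v'}$, for $g\in R^m$ an arrow out of $v$. For large $m$ we claim that
$$\max b_\beta(Y_v^0)=F^+(\beta)+m\ell,\qquad \min b_\beta(Y_v^0)=F^-(\beta)-m\ell .$$
The first value is attained by prolonging an optimal path along a critical cycle. By \eqref{eq:disp}, no path through a critical frame exceeds it. A path avoiding the critical directions has weight tending to $-\infty$ with its length, so it does not exceed it either. The second equation is proved in the same way, using paths that end at $\beta$.

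Let $Y_v$ be the closed $C$--neighborhood of $Y_v^0$, with one constant $C$ large enough that all $Y_v$ are connected. Then
$$b_\beta(Y_v)=[F^-(\beta)-m\ell-C,\;F^+(\beta)+m\ell+C],$$
and \eqref{eq:matched} shows that $Y$ is a band with shift $\delta$.
\end{proof}

\begin{lemma}\label{le:shift}
Let $R$ be a correspondence from $M$ to $M'$, and let $Y,Y'$ be invariant bands at $\p\in S$ with shifts $\delta,\delta'$. Then $\delta(\beta)=\delta'(\beta')$ for all $(\beta,\beta')\in R_*$.
\end{lemma}
\begin{proof}
The arrows of $R$ conjugate the local groups of $M$ onto those of $M'$, and $R$ induces a bijection on $L$--classes. So $\epsilon=\delta'(\beta')-\delta(\beta)$ depends only on the $L$--class $Z$ of the cusp of $\beta$.

Let $V$ and $V_1$ be the classes of pieces carrying $Z$ and $\sigma Z$. Let $d(V)$ be the maximum of $\dist(gy,y')$ over $g\in R$ from $v\in V$ to any $v'$, and over $y\in Y_v$ and $y'\in Y'_{v'}$. Take $g,y,y'$ attaining it. The cusp points of $Z$ are dense in $E_\p$, so $b_{g\beta}(y')-b_\beta(y)$ takes both values $\pm d(V)$ on frames in $Z$. Since $R$ is closed, the band condition shows that both values $\epsilon\pm d(V)$ occur as such differences on the other side of the tori. Hence $d(V_1)\ge d(V)+|\epsilon|$. By symmetry $d(V)\ge d(V_1)+|\epsilon|$, so $\epsilon=0$.
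\end{proof}

In particular, all invariant bands of $M$ at $\p\in S$ have the same shift $\delta_\p$. It vanishes unless $\p\mid n$.

\section{Minimal graphs}\label{sec:graphs}

\begin{definition}[Minimal graph]\label{def:graph}
The \emph{minimal graph} of $M$ has a vertex for each $L$--class of pieces and a directed edge for each $L$--class of cusps not coming from $\partial M$. Edges are reversed by $\sigma$, and an edge may equal its reverse. The labels are:
\begin{enumerate}
\item at each vertex, the local group $L_v\subset\PGL_2(\C)$ of a representative piece, with each outgoing edge identified with an orbit of its parabolic fixed points;
\item on each edge, the map induced by $\sigma$ on frames modulo the local groups;
\item on each edge, the shifts $\delta_\p$ for $\p\in S$.
\end{enumerate}
An \emph{isomorphism} is an isomorphism of graphs, together with elements of $\PGL_2(\C)$ conjugating each vertex group onto the corresponding one, which respects all these data.
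\end{definition}

Note that $L_v$ determines the frames and the set $S$. For a manifold with a non-arithmetic piece this is the minimal graph of \cite{BN2}, apart from conventions about orientation.

The next proposition shows that the shifts are the only further obstruction to keeping scale factors bounded.

\begin{proposition}\label{prop:build}
Let $M$ be flexible. Let $I$ be a closed set of arrows from a manifold $M_1$ to $M$, such that $LI=I$ and $I$ is a finite union of cosets $L_vg$. Suppose that for each $\p\in S$ there are bands $Y^1_\p$ and $Y_\p$ for $M_1$ and $M$ whose shifts agree on all pairs in $I_*$, and that these are the base points for almost all $\p$. Let $d_\p\ge0$ be numbers, almost all zero. Then
$$R=\{g\in I:\ \dist(gY^1_\p,Y_\p)\le d_\p\text{ for all }\p\in S\}$$
is a correspondence if it is nonempty. Here $\dist$ is the least distance between two sets.
\end{proposition}
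\begin{proof}
The arrows of $R$ move base points a bounded distance at each prime, and preserve them at almost all primes. For $\p\in S$ this is by definition, and for $\p\notin S$ it holds on all of $I$. So $R$ is a finite union of double cosets.

Let $g\in R$ and let $\beta$ be a frame. For $\p\in S$ choose $y^1\in Y^1_\p$ and $y\in Y_\p$ with $\dist(gy^1,y)\le d_\p$. Put $\beta'=\sigma g\beta$. The bands of the adjacent pieces contain points $z^1,z$ with
$$b_{\sigma\beta}(z^1)=b_\beta(y^1)+\delta,\qquad b_{\beta'}(z)=b_{g\beta}(y)+\delta,$$
for the same number $\delta$. Choose $g_1\in I$ with $g_1\sigma\beta=\beta'$. Then
$$|b_{\beta'}(g_1z^1)-b_{\beta'}(z)|\le d_\p .$$

Let $\xi'$ be the cusp point of $\beta'$. Consider the $u\in W_{\xi'}\otimes_kk_\p$ for which $ug_1z^1$ and $z$ lie on a common ray to $\xi'$. They form a nonempty open set, which contains all integral translations for almost all $\p$. By additive strong approximation, one $u\in W_{\xi'}$ lies in all these sets and also in $K_\q$ for every $\q\notin S$. By Lemma \ref{le:local}, $u\in L$. Then $ug_1$ belongs to $R$ and takes $\sigma\beta$ to $\sigma g\beta$. So $R$ is closed.
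\end{proof}

\begin{proof}[Proof of Classification Theorem]
By Proposition \ref{prop:qi}, we must show that there is a correspondence from $M$ to $M'$ exactly when their minimal graphs are isomorphic. A correspondence conjugates local groups, and induces a bijection on $L$--classes of frames that commutes with $\sigma$. It preserves shifts by Lemma \ref{le:shift}.

Conversely, the conjugating elements of an isomorphism take cusp points to cusp points and are arrows. Composing them on both sides with the groupoids of $M$ and $M'$ gives a closed set $I$. In the rigid case the $\Gamma_v$ have finite index in the local groups, so $I$ is a correspondence. In the flexible case, apply Proposition \ref{prop:build} to the bands of Theorem \ref{th:band}, with the $d_\p$ large enough that $R$ contains a given arrow of $I$.
\end{proof}

\begin{remark}\label{rem:example}
Fix $k$ and an inert prime $p>3$. For $j\ge1$, glue each cusp of $\H^3/\Gamma(3p^j)$ to the cusp it covers in a copy of $\H^3/\Gamma(3)$, by the scalar $p^{-j}$, so as to obtain a closed manifold $M^{(j)}$. Any $\Gamma(3)$--double coset in $\PGL_2(k)$, used between all pairs of pieces on the same side, is a self-correspondence. So all local groups are $\PGL_2(k)$.

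The base points form a band at $p$, with shift $2j$ on one side and $-2j$ on the other. The proof of Lemma \ref{le:shift}, applied to the arrows exchanging the sides, shows that there are no such arrows in $L$. Thus the minimal graphs of the $M^{(j)}$ differ only in their shifts, and no two of these manifolds have quasi-isometric groups.
\end{remark}

\section{The algorithm}\label{sec:algorithm}

The set $S$ may be infinite, so we must limit the primes that a correspondence needs to use. We choose $n$ to serve for both manifolds under discussion. Suppose all pieces are arithmetic. A \emph{congruence correspondence} is one that is a union of $\Gamma(n)$--double cosets. A correspondence \emph{involves} $\q$ if one of its arrows moves the standard vertex of $X_\q$. An involved prime not dividing $n$ lies in $S$.

\begin{lemma}\label{le:hecke}
Let $R$ be a congruence correspondence.
\begin{enumerate}
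\item Let $\q\in S$ and $\q'=\mu\q\ne\q$ be admissible primes not dividing $n$, where $\mu\equiv1\pmod n$, and $\mu$ is rational unless all gluing maps are complex linear. Then there is a congruence correspondence between the same manifolds that does not involve $\q$, and involves no new prime except possibly $\q'$.
\item Let $p\equiv-1\pmod n$ be a prime not involved in $R$. Then the pairs $(\beta,(-p)^{\pm1}\beta')$ with $(\beta,\beta')\in R_*$ form the relation of a correspondence.
\end{enumerate}
\end{lemma}
\begin{proof}
Write translations as $y\mapsto y+t\det(x,y)x$, with $x\in k^2\setminus0$ and $t\in k^*$. The pairs $(sx,t)$ and $(x,s^2t)$ give the same translation, and a matrix $g$ acts by $(x,t)\mapsto(gx,t/\det g)$.

Let $K$ be the principal congruence subgroup of level $n$ in $\GL_2(\widehat\OO)$. For nonzero $x,x'\in k^2$,
$$x'\in\Gamma(n)g\Gamma(n)x\iff x'\in KgKx .$$
Indeed, the stabilizers of $x$ and $x'$ in $K$ realize all determinants in $\det K$, so the two factors can be taken in $K(n)$. Strong approximation then replaces the right factor by an element of $\Gamma(n)$, and strong approximation in the unipotent stabilizer of $x'$ replaces the left factor.

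Suppose that at $\q\nmid n$ the elementary divisors of $g$ have exponents $(i,i+s)$. The condition at $\q$ says that the valuation of $x'$ exceeds that of $x$ by $i+j$, for some $j$ with $0\le j\le s$. The lag at $\q$ is then $s-2j$ edges.

For (1), change the double coset $KgK$ at two primes. Replace the exponents at $\q$ by $(i,i)$, and add $s$ to the larger exponent at $\q'$. By strong approximation the new double coset contains a rational matrix $g'$ with $\det g'=\mu^s\det g$. The set $Kg'Kx$ consists exactly of the vectors $\mu^jx'$, with $x'$ and $j$ as above. Do this for every double coset in $R$. The effect on $R_*$ is to replace each pair $(\beta,\beta')$ by $(\beta,\mu^{2j-s}\beta')$. Now $\sigma$ commutes with multiplication by $\mu$, and by \eqref{eq:lag} it preserves lags at $\q$. So the new relation is $\sigma$--invariant.

For (2), note that $p$ is inert in every $k_v$. Replace the exponents $(i,i)$ at $p$ by $(i,i+1)$, and take $\det g'=-p\det g$. The same computation gives the stated relation.
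\end{proof}

\begin{proposition}\label{prop:criterion}
A manifold is flexible if and only if its pieces are arithmetic and it has a congruence self-correspondence. In that case every large prime $p\equiv-1\pmod n$ lies in $S$, and multiplication by $-p$ preserves each $L$--class of frames.
\end{proposition}
\begin{proof}
If $M$ is flexible, apply Proposition \ref{prop:build} with $I=L$. The group $\Gamma(n)$ lies in $L_v$ by Lemma \ref{le:local}, and it preserves the bands because it lies in $\widehat\Gamma_v$. So we obtain a congruence correspondence. Conversely, given one, Lemma \ref{le:hecke}(2) shows that $\beta$ and $-p\beta$ are always in the same $L$--class. Hence $p\in S$.
\end{proof}

\begin{proof}[Proof of Decidability Theorem]
One can compute the geometric decompositions, the gluing maps, and the lattices $\Gamma_v$ as groups of algebraic matrices (see \cite{AFW}). A piece is arithmetic exactly when its traces are integral and its invariant trace field is imaginary quadratic \cite{MR}. So the arithmetic pieces and the integer $n$ can be computed. For non-arithmetic pieces, the algorithm of Goodman, Heard and Hodgson \cite{GHH} decides commensurability and finds the commensurator. It therefore lists the finitely many double cosets of arrows between such pieces.

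The relation defined by a double coset consists of one orbit under change of basis for each cusp of $\Gamma_v\cap g^{-1}\Gamma_{v'}g$. So one can check whether a finite union of double cosets is a correspondence. It remains to compute a finite set of double cosets between arithmetic pieces to which the search may be restricted.

If all pieces are arithmetic, we make two preparations for each manifold. First, we find a finite set $P_1$ of primes not dividing $n$ that represents all ray classes modulo $n$. These are the ray classes of $k$ if all gluing maps are complex linear, and the invertible residue classes of $\Z$ otherwise.

Second, for each admissible $\p\mid n$ and each partition of the set of cusps, we decide whether there is a band whose shift is constant on the parts, and if so we compute one. This is possible because $\widehat\Gamma_v\backslash X_\p$ is a computable finite tree with finitely many rays attached. An invariant compact connected set is thus specified by finitely many real parameters, and the endpoints of $b_\beta(Y_v)$ are piecewise linear functions of them with rational coefficients. The question reduces to finitely many systems of linear inequalities. We do not know which partition is the one into $L$--classes, but Theorem \ref{th:band} guarantees that our list contains an invariant band for each $\p\in S$ dividing $n$.

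Compute $\rho$ such that these bands, and the fixed sets of the $\Gamma_v$ at primes dividing $n$, lie within distance $\rho$ of the standard vertices. We claim that \emph{if a correspondence exists, there is one that moves standard vertices by at most $4\rho+2$, and only at primes dividing $n$ or lying in $P_1$.} These conditions define a computable finite set of double cosets.

Let $I$ be the union of all correspondences from $M$ to $M'$. If $\p\notin S$, an arrow of $I$ takes a point fixed by $L_v$ to a point fixed by $L_{v'}$. So it moves the standard vertex by at most $2\rho$, and fixes it if $\p\nmid n$. This proves the claim in the rigid case.

In the flexible case, Lemma \ref{le:shift} and Proposition \ref{prop:build} give a congruence correspondence. Repeated use of Lemma \ref{le:hecke}(1) then gives $g_0\in I$ that moves standard vertices only at primes dividing $n$ or lying in $P_1$. The group $\SL_2(k_\p)$ has two orbits of vertices. So by Lemma \ref{le:local} we may multiply $g_0$ by an element of a local group, without involving new primes, so that at each $\p\in S$ it moves the standard vertex by at most one edge. An edge has length at most $2$. Apply Proposition \ref{prop:build} again, using the invariant bands in our list, with $d_\p=2\rho+2$ at the primes just named and $d_\p=0$ elsewhere. The result contains $g_0$ and satisfies the claim.
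\end{proof}

In the flexible case the correspondence just found is a congruence correspondence. By Proposition \ref{prop:criterion}, the same finite search with $M'=M$ decides whether $M$ is flexible.

\section{Commensurability}\label{sec:comm}

\begin{proof}[Proof of Commensurability Theorem for rigid manifolds]
We may assume there is a correspondence from $M$ to $M'$. The union $I$ of all of them is again a correspondence. For each double coset in $I$, let $N_g$ be the common cover of the two pieces with group $\Gamma_v\cap g^{-1}\Gamma_{v'}g$. Each cusp of $N_g$ has a \emph{type}, namely a pair $(\beta,\beta')\in I_*$ up to simultaneous change of basis.

Fix a type, with frames at $\xi$ and $\xi'$, and use the frames to identify $W_\xi$ with $W_{\xi'}$. Let $\Lambda_\xi$ be the lattice of translations in $L_v$ fixing $\xi$. The arrows of $I$ taking $\beta$ to $\beta'$ form a coset of $\Lambda_\xi$. So the $N_g$ together have $[\Lambda_\xi:\Gamma_\xi+\Gamma_{\xi'}]$ cusps of this type, each with lattice $\Gamma_\xi\cap\Gamma_{\xi'}$. The cusps of type $(\sigma\beta,\sigma\beta')$ have the same lattice, and their number is multiplied by
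$$\theta=[\Lambda_{\sigma\xi}:\Gamma_{\sigma\xi}]\,/\,[\Lambda_\xi:\Gamma_\xi].$$
This is the ratio of the covolumes of the two lattices $\Lambda$, so it depends only on the $L$--class $Z$ of $\xi$.

For an $L$--class $V$ of pieces put $\deg V=\sum_{v\in V}[L_v:\Gamma_v]$. If $V$ carries $Z$, then $\deg V$ is the sum of $[\Lambda_\xi:\Gamma_\xi]$ over the cusps in $Z$, multiplied by the order of the rotation group of the stabilizer of $\xi$ in $L_v$. This order is the same for $Z$ and $\sigma Z$. Hence the class $V_1$ carrying $\sigma Z$ has $\deg V_1=\theta\deg V$.

Let $C$ be a common multiple of the degrees, and take $C/\deg V$ copies of each $N_g$ over $V$. Then each type occurs as often as its image under $\sigma$, so we can glue the cusps in pairs. A component of the result covers both $M$ and $M'$, since changing a gluing map by a translation does not change the manifold.
\end{proof}

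\begin{proof}[Proof of Commensurability Theorem for flexible manifolds]
For each prime $p$ as in Proposition \ref{prop:criterion} we construct a manifold $M_p$. In this proof we measure distances and Busemann functions on $X_p$ in edges, and put $q=p^2$.

Let $N_v$ be the cover of the piece $v$ given by the kernel of reduction modulo $p$. Its cusp lattices are the $p\Gamma_\xi$. Each of its cusps determines one of the $q+1$ edges at $o\in X_p$, and the cusps over a given cusp of $v$ are evenly distributed among these edges.

Let $t$ be a sufficiently divisible integer. For $v$ on the first side, take enough copies of $N_v$ to have $t$ cusps over each cusp of $v$, and mark two edges at $o$. For $v$ on the second side, take enough copies of $N_v$ to have $2t/3$ cusps over each cusp, mark three edges at $o$, and add $t/3$ copies of $v$ itself. Call a cusp of $N_v$ \emph{marked} if its edge is marked.

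Over each torus of $M$, each side now has $t$ cusps, of which $2t/(q+1)$ are marked. Glue marked cusps to marked cusps and the others to each other. Use the gluing maps of $M$, multiplied by $(-p)^{\pm1}$ where this is needed to match the lattices. Let $M_p$ be a component of the result. Counting marked cusps shows that in $M_p$ too, one third of the tori over each torus of $M$ meet an original piece.

By Proposition \ref{prop:criterion}, the arrows of $L$, regarded as arrows from $M_p$ to $M$, form a closed set. At primes of $S$ other than $p$, the bands of $M$ are bands of $M_p$ with the same shifts. At $p$, let $Y$ be the $1$--neighborhood of $o$ for an original piece, and the $1$--neighborhood of the set of far endpoints of the marked edges for a copy of $N_v$. If $\beta$ is a basis of a cusp lattice of $M_p$, then $b_\beta(o)$ is $0$ in the first case and $-1$ in the second. So $b_\beta(Y)$ is $[-3,1]$ at marked cusps and $[-1,1]$ at all others. Thus $Y$ is a band with shift $0$. By Proposition \ref{prop:build}, $\pi_1(M_p)$ is quasi-isometric to $\pi_1(M)$.

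Suppose that $M_p$ and $M_{p'}$, with $p'\ne p$, have a common finite cover $N$. For a piece $u$ of $N$, the base points of the two manifolds give vertices $x_u,x'_u\in X_p$. This holds even if orientations are reversed, since complex conjugation acts on $X_p$. Let $\epsilon_u$ be $0$ if $u$ covers an original piece of $M_p$, and $1$ otherwise. Both $b_\beta(x_u)+\epsilon_u$ and $b_\beta(x'_u)$ agree on the two sides of each torus of $N$. So the number
$$\nu=b_\beta(x'_u)-b_\beta(x_u)-\epsilon_u$$
depends only on the torus.

Fix a torus of $M$. Sum $z^\nu$ over the tori of $N$ lying over it by way of $M_p$, weighted by their degrees over $M_p$. The closure of $\Gamma_v$ contains $\SL_2(\OO_p)$, so the contribution of a piece $u$ is a positive multiple of $z^{-\epsilon_u}\Pi_d(z)$. Here $d=\dist(x_u,x'_u)$, and $\Pi_d(z)$ is the average of $z^{b_\zeta(x'_u)-b_\zeta(x_u)}$ over ends $\zeta$ distributed uniformly as seen from $x_u$. The Laurent polynomial $\Pi_d$ depends only on $d$, and has highest exponent $d$ and lowest exponent $-d$.

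Computing the sum from the two sides gives
$$z^{-1}A(z)=z^{-1}A'(z)+A''(z),$$
where $A,A',A''$ are linear combinations of the $\Pi_d$. The term $A''$ comes from the original pieces, so it is nonzero. In any nonzero linear combination of the $\Pi_d$, the highest and lowest exponents add up to zero. This cannot hold for both $A''$ and $A-A'=zA''$. So the manifolds $M_p$ are pairwise incommensurable.
\end{proof}

\end{document}
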